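\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\H{{\mathbb H}}\def\K{{\mathbb K}}
\def\Z{{\mathbb Z}}\def\P{{\mathbb P}}\def\A{{\mathbb A}}\def\D{{\mathbb D}}
\def\N{{\mathcal N}}\def\I{{\mathcal I}}
\def\Ga{\Gamma}\def\ga{\gamma}\def\La{\Lambda}\def\Si{\Sigma}\def\si{\sigma}
\def\Om{\Omega}\def\om{\omega}\def\al{\alpha}
\def\<{\langle}\def\>{\rangle}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\pr{\operatorname{pr}}\def\vcd{\operatorname{vcd}}\def\dist{\operatorname{dist}}
\def\Def{\operatorname{Def}}\def\Bx{\operatorname{Box}}\def\Hom{\operatorname{Hom}}
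\def\Th{\operatorname{Th}}\def\AdS{\mathrm{AdS}}\def\II{\mathrm{II}}

\title{Anosov subgroups with empty domain of discontinuity:\\ uniformization and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the subgroups of $U(p,q)$ and $Sp(p,q)$, $p\geq q$, which are Anosov with respect to isotropic lines and whose domain of proper discontinuity in the manifold of maximal isotropic subspaces is empty. In the complex case we prove that the limit set bounds a spacelike complex submanifold of projective space. Hence the group is virtually the fundamental group of a smooth projective variety, and its representation underlies a variation of Hodge structure. In the quaternionic case, for $p>q$, we prove that the group is a uniform lattice of $Sp(p,1)$ up to a compact factor. No regularity of the limit set is assumed. As an application, every closed anti-de Sitter manifold of dimension five is finitely covered by a circle bundle, with timelike geodesic fibers, over a smooth projective surface.
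\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Ga$ be an Anosov subgroup of a semisimple Lie group $G$. Kapovich, Leeb and Porti \cite{KLP}, extending work of Guichard and Wienhard \cite{GW}, showed that $\Ga$ acts properly discontinuously and cocompactly on the complement, in a flag manifold, of any balanced thickening of its limit set. This complement can be empty. In rank one, this happens precisely for the uniform lattices. In higher rank, emptiness is related in \cite{KLP} to packings of the visual boundary by balls of radius $\frac\pi2$. Many packings are ruled out there, but some do exist, for instance for $O(4,2)$, which is locally isomorphic to $SU(2,2)$. In this paper we ask what the groups with empty domain are. For the unitary groups the answer is that they come from algebraic geometry (Theorems~\ref{thm:unif} and~\ref{thm:ads}). For the quaternionic unitary groups it is that they are rank one lattices (Theorem~\ref{thm:quat}).

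Let $\K$ be $\R$, $\C$ or $\H$, and let $m=\dim_\R\K$. Let $V=\K^{p,q}$ with $p\geq q\geq1$ and $p\geq 2$, and let $G$ be its isometry group. We consider two flag manifolds: the manifold $\N\subset\P(V)$ of isotropic lines and the manifold $\I$ of maximal isotropic subspaces. By an \emph{Anosov subgroup} $\Ga<G$ we always mean one which is Anosov with respect to $\N$. It has a limit set $\La\subset\N$, and the associated cocompact domain of proper discontinuity is
$$\Om=\I-\Th(\La),\qquad \Th(\La)=\{u\in\I : u \hbox{ contains a line of }\La\}.$$
The virtual cohomological dimension satisfies $\vcd(\Ga)\leq mp$, and
$$\Om=\emptyset\quad\Leftrightarrow\quad\vcd(\Ga)=mp,$$
see Lemma~\ref{lem:ovoid}. So the groups with empty domain are the Anosov subgroups of the largest possible dimension. The basic examples are the uniform lattices in the isometry group of a subspace $\K^{p,1}\subset V$.

For $\K=\R$ this class is large and flexible. The limit sets are Lipschitz spheres and bound invariant spacelike submanifolds \cite{SST}. The groups fill out connected components of representation varieties \cite{BK}. They include Coxeter groups and Gromov--Thurston groups which are not lattices \cite{LM,MST}.

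For $\K=\C$ or $\H$ the convexity which underlies the real theory is missing, because a hyperplane no longer separates, and the limit sets are a priori only H\"older spheres. We show that the groups are nevertheless far more constrained than over $\R$. Let $\D\subset\P(V)$ be the domain of negative lines. Its tangent space at $o$ is $\Hom(o,o^\perp)$, which we identify with $o^\perp$ up to a scalar. A submanifold of $\D$ is \emph{spacelike} if its tangent spaces are positive definite. Our main result is:

\begin{thm}[Uniformization]\label{thm:unif}
Let $\Ga<U(p,q)$ be an Anosov subgroup with $\Om=\emptyset$. Then, possibly after reversing the sign of the form if $p=q$, there is a $\Ga$-invariant spacelike \emph{complex} submanifold $\Si\subset\D$ of complex dimension $p$ whose closure in $\P(V)$ is $\Si\sqcup\La$. It is diffeomorphic to $\R^{2p}$, and $\Ga$ acts on it properly discontinuously and cocompactly.

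If $\Ga$ is torsion-free, then $\Si/\Ga$ is a smooth projective variety. The flat bundle on it with fiber $V$ underlies a polarized complex variation of Hodge structure with Hodge numbers $(1,p,q-1)$.
\end{thm}

\begin{thm}[Quaternionic rigidity]\label{thm:quat}
Let $p>q$, and let $\Ga<Sp(p,q)$ be an Anosov subgroup with $\Om=\emptyset$. Then $\Ga$ preserves a subspace of signature $(p,1)$ and acts on it, with finite kernel, as a uniform lattice of $Sp(p,1)$.
\end{thm}

Such lattices are arithmetic \cite{Cor,GS}. In the complex case, the known restrictions on K\"ahler groups \cite{CT,DP} give, for instance:

\begin{cor}[Nonemptiness]
Let $\Ga<U(p,q)$ be an Anosov subgroup. Then $\Om\neq\emptyset$ unless $\Ga$ is virtually the fundamental group of an aspherical smooth projective $p$-fold. In particular, $\Om\neq\emptyset$ and $\vcd(\Ga)<2p$ if $\Ga$ acts geometrically on a CAT(0) cube complex or on a real hyperbolic space.
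\end{cor}

The case $p=q=2$ concerns Lorentz manifolds of constant negative curvature, because $PU(2,2)$ is the identity component of the isometry group of the anti-de Sitter space $\AdS^5$. The \emph{standard} closed anti-de Sitter $5$-manifolds are circle bundles over complex hyperbolic surfaces. The study of general ones goes back to Zeghib \cite{Z}. We determine their structure:

\begin{thm}[Closed anti-de Sitter $5$-manifolds]\label{thm:ads}
(i) Let $S$ be a smooth projective surface whose universal cover $\tilde S$ is not the bidisc. Let $\varphi:\tilde S\to\D\subset\P(\C^{2,2})$ be a spacelike holomorphic immersion which is equivariant for a homomorphism $\pi_1(S)\to PU(2,2)$. Then $\varphi$ determines a circle bundle $M(S,\varphi)\to S$ with an anti-de Sitter metric for which the fibers are timelike geodesics.

(ii) Every closed anti-de Sitter $5$-manifold has a finite cover which is isometric to a finite cover of some $M(S,\varphi)$.
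\end{thm}

Part (i) is a short curvature computation. The substance is part (ii). Its proof establishes for $\AdS^5$ the Geometric Fibration Conjecture of Tholozan, see \cite{KMT}, which predicts that compact quotients of a reductive homogeneous space fiber over closed aspherical manifolds, with translates of the maximal compact subspace as fibers.

\medskip
We outline the proofs. In Heisenberg coordinates, $\La$ is the graph of a continuous map $f$. We zoom in at Lebesgue generic points of this graph and show that the rescalings degenerate completely (section~\ref{sec:resc}). It follows that $f$ can be approximated by smooth maps whose horizontal derivatives become $\K$-linear in $L^1$. Over $\H$ this forces $\La$ to be linear. Over $\C$ it gives a complex Burgers equation. From this equation we deduce that certain circles in $\La$ have vanishing moments and bound holomorphic discs (section~\ref{sec:22}). These discs sweep out $\Si$ (section~\ref{sec:unif}).

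\begin{rem}[Related work and sources of ideas]
Kassel and Tholozan \cite{KT} proved that compact quotients of $\AdS^5$ come from Anosov subgroups, and we rely on this. Their work also shows that Theorem~\ref{thm:unif} applies to all compact quotients of $SU(2n,2)/Sp(n,1)$. Filip \cite{F} obtained Anosov representations from variations of Hodge structure; Theorem~\ref{thm:unif} goes in the opposite direction.

Zooming in at generic points is classical in rank one \cite{T}. Volumes of shadows in Lipschitz limit sets were estimated in \cite{PSW}. For real analytic solutions, the relation between our Burgers equation and complex surfaces in $\C P^3$ is Kerr's theorem \cite{P}. The use of moments to fill in boundaries is due to Wermer \cite{W} and Harvey--Lawson \cite{HL}, and in projective space to Dolbeault--Henkin \cite{DH}. Their theorems require rectifiable boundaries and do not apply here.
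\end{rem}

\begin{rem}
Theorem~\ref{thm:quat} does not cover $Sp(p,p)$. We also do not classify the projective varieties which occur in Theorems~\ref{thm:unif} and~\ref{thm:ads}.
\end{rem}

\section{Geometric preliminaries}

From now on $\K$ is $\C$ or $\H$. Scalars act on the right, and $\<\cdot,\cdot\>$ is linear in the second variable. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to uniform positive factors.

\subsection{Charts and ovoids}

Put $k=p-q$. A \emph{chart} is a system of linear coordinates $(t,a,z,f,w)\in\K\times\K^{q-1}\times\K^k\times\K^{q-1}\times\K$ on $V$ in which
$$\<v,v\>=|z|^2+\Re(a^*f)-\Re(\bar tw).$$
It distinguishes the $w$-axis $y_\infty\in\N$ and the subspace $u_\infty=\{t=a=z=0\}\in\I$. By Witt's theorem every incident pair in $\N\times\I$ arises in this way. We identify $\A=\P(V)-\P(y_\infty^\perp)$ with $\{t=1\}$, and on $\A$ we put
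$$b=w-a^*f-|z|^2,\qquad\hbox{so that}\qquad\<v,v\>=-\Re b .$$
Thus $(a,z,f,b)$ with $b\in\Im\K$ are coordinates on $\N\cap\A$. Let
$$\pr:\N\cap\A\to Y:=\K^{p-1}\times\Im\K,\qquad (a,z,f,b)\mapsto(a,z,b).$$
The hyperplanes of $u_\infty$ not containing $y_\infty$ are the subspaces $U_a=\{(0,0,0,f,a^*f)\}$. The fibers of $\pr$ are precisely the affine parts of those $u\in\I$ which meet $u_\infty$ in such a hyperplane.

The hyperplanes $x^\perp$, $x\in\N$, define the \emph{horizontal distribution} on $\N$. In a chart it is given by
\begin{equation}\label{eq:hor}
db=z^*dz-dz^*z+f^*da-da^*f .
\end{equation}
The fibers of $\pr$ are horizontal.

A subset of $\N$ is \emph{antipodal} if no two distinct points of it are orthogonal. An \emph{ovoid} is a compact subset $\La\subset\N$ such that every $u\in\I$ contains exactly one point of $\La$. Ovoids are antipodal, and by compactness the point depends continuously on $u$.

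\begin{lem}[Ovoids]\label{lem:ovoid}
Let $\La\subset\N$ be compact and antipodal. In any chart with $y_\infty\in\La$, the map $\pr$ extends to an embedding $\La\to Y\cup\{\infty\}\cong S^{mp-1}$. The set $\La$ is an ovoid if and only if $\check H^{mp-1}(\La;\Z)\neq0$. In this case the embedding is onto, and $\La':=\La-\{y_\infty\}$ is the graph of a continuous map $f:Y\to\K^{q-1}$.
\end{lem}
\begin{proof}
By antipodality, $\La'\subset\A$ and $\pr|_{\La'}$ is injective. It is proper, because $y_\infty$ is not in the closure of the preimage under $\pr$ of any bounded set. This gives the embedding, which is onto if $\La$ is an ovoid. Conversely, if $\check H^{mp-1}(\La)\ne0$, then it is onto in every such chart. So $\Th(\La)$ contains, together with any $u$, all $u'\in\I$ meeting $u$ in a hyperplane. Any two elements of $\I$ are joined by finitely many such steps, hence $\Th(\La)=\I$.
\end{proof}

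In the presence of an ovoid, we only use charts with $y_\infty\in\La$.

We record a consequence of Lewy's extension theorem.

\begin{lem}[CR functions on the null cone]\label{lem:cr}
Let $p,q\geq2$. A continuous CR function on the cone of nonzero isotropic vectors in $\C^{p,q}$ which is homogeneous of degree $N\geq0$ under $\C^*$ is the restriction of a homogeneous polynomial.
\end{lem}
\begin{proof}
The Levi form of this connected hypersurface has eigenvalues of both signs. So near each point the function extends uniquely to a holomorphic germ \cite{B}. The derivatives of order $N+1$ of these germs define functions on the cone which are homogeneous of degree $-1$. They are holomorphic on each punctured isotropic plane, and therefore vanish. Hence the germs are polynomials, all equal by connectedness.
\end{proof}

\subsection{Anosov subgroups}

We fix an auxiliary norm on $V$ and a Riemannian distance on $\P(V)$. We write $\si_1\geq\si_2\geq\dots$ for singular values, and we put $\varrho(x,y)=|\<x,y\>|$, computed with unit vectors. We use the following standard properties of an infinite Anosov subgroup $\Ga$, see \cite{GW,GGKW,KLP2}.
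\begin{itemize}
\item[(A1)] $\Ga$ is word hyperbolic, and $\La$ is antipodal and equivariantly homeomorphic to $\partial_\infty\Ga$. If $\La$ is infinite, then $\Ga$ acts minimally on it, and properly and cocompactly on its distinct triples.
\item[(A2)] If $\ga_n\to\infty$ in $\Ga$, then every accumulation point of $\ga_n/\si_1(\ga_n)$ has rank one, image in $\La$, and kernel $y^\perp$ for some $y\in\La$. Elements of infinite order are proximal.
\item[(A3)] $\si_2/\si_1\lesssim\si_1^{-c}$ on $\Ga$, for some $c>0$.
\end{itemize}
By \cite{BM}, $\vcd(\Ga)-1$ is the top degree in which $\La$ has nonzero \v Cech cohomology. So $\Om=\emptyset$ if and only if $\La$ is an ovoid, if and only if $\vcd(\Ga)=mp$. \emph{We assume this from now on.}

\begin{lem}[Quantitative antipodality]\label{lem:quant}
There is $c>0$ such that for all $x_1,x_2,x_3\in\La$,
\begin{equation}\label{eq:quant}
\varrho(x_1,x_3)\lesssim\varrho(x_1,x_2)+\varrho(x_2,x_3),\qquad \dist(x_1,x_2)\lesssim\varrho(x_1,x_2)^c .
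\end{equation}
\end{lem}
\begin{proof}
We may assume that the points are distinct. Write $x_i=\ga x_i'$, where the $x_i'$ are unit vectors representing a triple from a fixed compact set. With $N_i=|\ga x_i'|$ we have $\varrho(x_i,x_j)\asymp1/(N_iN_j)$. A hyperplane $y^\perp$ with $y\in\La$ contains only one point of $\La$. So by (A2) at least two of the $N_i$ are comparable to $\si_1(\ga)$. Hence the two largest of the three numbers $\varrho(x_i,x_j)$ are comparable, which gives the first inequality.

For the second one, choose $x_3$ at a definite distance from $x_1$ and $x_2$. Then $N_1\asymp N_2$, so both are comparable to $\si_1$. Therefore $\varrho(x_1,x_2)\asymp\si_1^{-2}$ and $\dist(x_1,x_2)\lesssim\si_2/\si_1$. Now apply (A3).
\end{proof}

\begin{lem}[The span of the limit set]\label{lem:span}
The span $V_0$ of $\La$ is nondegenerate. Possibly after reversing the sign of the form if $p=q$, it has signature $(p,q')$ with $q'\leq q$.
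\end{lem}
\begin{proof}
Let $j$ be the dimension of the radical of $V_0$, and let $(p',q')$ be the signature of the quotient by the radical. Then $p'\leq p-j$ and $q'\leq q-j$. The sphere $\La$ embeds as an antipodal set of isotropic lines in this quotient. By Lemma~\ref{lem:ovoid}, $\max(p',q')\geq p$.
\end{proof}

Since $V_0^\perp$ is definite, $\Ga$ acts on $V_0$ with finite kernel as an Anosov subgroup with limit set $\La$. If $q'=1$, then $\La$ is the full sphere of isotropic lines in $V_0$, and $\Ga$ acts as a uniform lattice. Theorems~\ref{thm:unif} and~\ref{thm:quat} then hold, with $\Si=\D\cap\P(V_0)$. So \emph{we may and do assume that $\La$ spans $V$ and that $q\geq2$.}

\subsection{Zariski density}

For $y\in\N$, let $\mathfrak t_y\subset\mathfrak g$ be the space of infinitesimal transvections $v\mapsto y\mu\<y,v\>$, $\mu\in\Im\K$.

\begin{lem}[Transvections]\label{lem:zar}
The spaces $\mathfrak t_y$, $y\in\La$, generate the Lie algebra $\mathfrak{su}(p,q)$, respectively $\mathfrak{sp}(p,q)$. The image of $\Ga$ in the adjoint group is Zariski dense.
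\end{lem}
\begin{proof}
Let $\mathfrak l$ be the Lie algebra which they generate. A nonzero $\mathfrak l$-invariant complex subspace of $V$ fails to be orthogonal to some $y\in\La$. So it contains $y$, and then by antipodality all of $\La$. Thus $\mathfrak l\otimes\C$ acts irreducibly on the complex vector space $V$. It also contains endomorphisms of rank one; for $\K=\H$ note that $\mathfrak t_y\otimes\C$ is the symmetric square of the complex plane $y$. By \cite{GQS}, an irreducible complex Lie algebra of traceless endomorphisms containing an element of rank one is the special linear algebra or the full algebra of a symplectic form. For $\K=\H$ this proves the first claim.

For $\K=\C$, suppose that $\mathfrak l$ preserves a symplectic form $\beta$. Write $\beta(v,\cdot)=\<Jv,\cdot\>$ with $J$ antilinear and invertible. The rank one elements of the symplectic algebra are the multiples of the maps $v\beta(v,\cdot)$, so every $y\in\La$ is $J$-invariant. The $J$-invariant lines form a finite disjoint union of real projective spaces of dimension at most $p+q-1\leq2p-1$. Since $p\geq2$, these cannot contain $S^{2p-1}$.

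Now let $\bar\Ga$ be the real Zariski closure of $\Ga$, with Lie algebra $\mathfrak h$. Let $x,y\in\La$ be the attracting and repelling points of an element $\ga$ of infinite order. The orbit $\bar\Ga x$ is semialgebraic and its closure contains $\La$. So its image under $\pr$ is dense and has interior points. By Sard's theorem, the orbit is transverse to the fibers of $\pr$ at some point. Hence it is transverse to the horizontal distribution there, and by homogeneity everywhere. In other words, the map $\mathfrak h\to\Im\K$, $X\mapsto\<x,Xx\>$, is onto. On $\mathfrak g$ this map is the projection to $\mathfrak t_y$, which is the sum of the generalized eigenspaces of $\operatorname{Ad}\ga$ of least modulus. As $\mathfrak h$ is $\operatorname{Ad}\ga$-invariant, $\mathfrak t_y\subset\mathfrak h$. By minimality, $\mathfrak l\subset\mathfrak h$.
\end{proof}

For a subspace $u$, we denote by $\om_u$ a unit vector in its top \emph{real} exterior power. So $|g\om_u|$ is the real Jacobian of $g$ on $u$.

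\begin{cor}[Unbounded distortion]\label{cor:dist}
For every isotropic subspace $U$ of dimension $q-1$ there are $u_1,u_2\in\I$ containing $U$ such that $|\eta\om_{u_1}|/|\eta\om_{u_2}|$ is unbounded for $\eta\in\Ga$.
\end{cor}
\begin{proof}
Choose any $u_1\supset U$. Zariski dense subgroups contain loxodromic elements \cite{BL}. After conjugating in $\Ga$, we find one, $\eta$, whose repelling point $u_-\in\I$ satisfies $u_-\cap u_1=0$. Since $U^\perp\cap u_-\neq0$, some $u_2\supset U$ meets $u_-$ nontrivially. Then $|\eta^n\om_{u_1}|$ grows at the maximal exponential rate, and $|\eta^n\om_{u_2}|$ grows at a smaller one.
\end{proof}

\section{Rescaling the limit set}\label{sec:resc}

In this section we fix a chart. We use the auxiliary norm whose square is $|z|^2+\frac12(|t|^2+|a|^2+|f|^2+|w|^2)$. Its stabilizer $K<G$ is a maximal compact subgroup.

\subsection{Boxes}

Let $V'=y_\infty^\perp/y_\infty\cong\K^{p-1,q-1}$, with coordinates $(a,z,f)$. Let $\I'$ be the manifold of its maximal isotropic subspaces, and let $W=u_\infty/y_\infty\in\I'$.

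Let $Q<G$ be the group of elements $\psi$ which multiply the vector $(0,0,0,0,1)$ by a positive number $r=r_\psi$. Such an element induces an isometry $g=g_\psi$ of $V'$. It acts affinely on $\A$, with linear part $rg$ on the coordinates $(a,z,f)$ and with factor $r^2$ in the $w$-direction. It multiplies the function
$$D(x,x')=|\<x,x'\>|,\qquad x,x'\in\A=\{t=1\},$$
by $r^2$. Let $P<Q$ be the stabilizer of $u_\infty$. Then $G=KQ$ and $Q=P(K\cap Q)$. An element $\psi\in P$ permutes the fibers of $\pr$, by affine maps with linear part $rg|_W$. It induces a diffeomorphism $\bar\psi$ of $Y$.

For an isometry $g$ of $V'$, let $s_1\geq\dots\geq s_{q-1}\geq1$ be its largest singular values. The others are their reciprocals and $1$, and $g^{-1}$ has the same singular values. For $W'\in\I'$ put
$$J_{W'}(g)=|g^{-1}\om_{W'}|,\qquad J(g)=\max_{W'\in\I'}J_{W'}(g)=(s_1\cdots s_{q-1})^m .$$
For $\psi\in P$, the Jacobian of $\bar\psi$ is the constant $r^{d}J_W(g)$, where $d=m(p+1)-2$.

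We write $B(x,r)=\{x'\in\La':D(x,x')<r^2\}$.

\begin{lem}[Rescalings]\label{lem:resc}
There is a compact set $C=KC\subset G$ containing $K$ with the following property. For all $x\in\La'$ and $r>0$ there is $\psi\in P$ with
$$\psi(0)=x,\qquad r_\psi=r,\qquad\psi^{-1}\in C\Ga .$$
\end{lem}
\begin{proof}
Choose $x'\in\La'$ with the same coordinates $a,z$ as $x$ and with $D(x,x')=r^2$. Some $\ga\in\Ga$ moves $(x,x',y_\infty)$ into a fixed compact set of distinct triples. As $G$ is transitive on antipodal pairs, there is a bounded $c\in G$ with $c\ga\in Q$ and $c\ga x=0$. Then $D(0,c\ga x')\asymp1$, so $r_{c\ga}\asymp1/r$. It remains to modify $c$ by a bounded dilation and by an element of $K\cap Q$.
\end{proof}

We call such a $\psi$ a \emph{rescaling at $(x,r)$}. More generally, we call $\psi\in Q$ \emph{admissible} if $\psi^{-1}\in C\Ga$. In that case $\psi^{-1}\La$ belongs to the compact family of ovoids
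$${\mathcal F}=\{c\La: c\in C,\ y_\infty\in c\La\}.$$
Their graph functions are locally uniformly bounded and equicontinuous. On the members of $\mathcal F$ containing $0$, the function $D(0,\cdot)$ is uniformly proper, since it is a constant multiple of $\varrho(0,\cdot)/\varrho(y_\infty,\cdot)$. After rescaling, this shows that $D$ satisfies the triangle inequality on $\La'$ up to a uniform factor.

\begin{lem}[Nearby rescalings]\label{lem:near}
Let $\psi,\psi'$ be rescalings at $(x,r)$ and $(x',r)$, where $x'\in B(x,\lambda r)$. Then $\psi^{-1}\psi'$ lies in a compact subset of $P$ which depends only on $\lambda$.
\end{lem}
\begin{proof}
Write $\psi^{-1}\psi'=c\ga c'^{-1}$ with $c,c'\in C$. This element carries a triple $(0,x_1,y_\infty)$ in $c'\La$ with $D(0,x_1)=1$ to a triple $(x_2,x_3,y_\infty)$ in $c\La$ with $x_2,x_3$ bounded and $D(x_2,x_3)=1$. Since $\Ga$ acts properly on triples, there are only finitely many possibilities for $\ga$.
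\end{proof}

Let $\nu=\nu_W$ be the pullback of Lebesgue measure under $\pr:\La'\to Y$. For any other $W'\in\I'$, choose $\tau\in K\cap Q$ with $g_\tau W=W'$, and let $\nu_{W'}$ be the pullback under the homeomorphism $\pr\circ\tau^{-1}:\La'\to Y$. These are Radon measures on $\La'$.

Fix a large round ball $B_0\subset\A$ centered at $0$. We require that it contain the part of every member of $\mathcal F$ lying over the unit ball of $Y$, and also the unit $D$-ball around $0$ in every member containing $0$. For admissible $\psi$ put $\Bx(\psi)=\La\cap\psi(B_0)$. Then, uniformly in $\psi$ and $W'$,
\begin{equation}\label{eq:vol}
\nu_{W'}(\Bx(\psi))\asymp r_\psi^{d}\,J_{W'}(g_\psi).
\end{equation}
Indeed, write $\tau^{-1}\psi=\psi_1\tau_1$ with $\psi_1\in P$ and $\tau_1\in K\cap Q$. The right hand side is the Jacobian of $\bar\psi_1$. The set $\pr(\tau_1\psi^{-1}\La\cap B_0)$ has measure $\asymp1$, because $\tau_1\psi^{-1}\La\in\mathcal F$.

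In the same way, if $\psi$ is a rescaling at $(x,r)$, then
$$B(x,r)\subset\Bx(\psi)\subset B(x,\lambda_0r)$$
for a uniform $\lambda_0$, and $\nu(B(x,\lambda r))\asymp r^dJ_W(g_\psi)$ for each fixed $\lambda$. So $\nu$ is doubling, and $(\La',D,\nu)$ is a space of homogeneous type. In such a space the Lebesgue differentiation theorem holds, see \cite{CW,He}: if $\nu'$ is a Radon measure whose absolutely continuous part has density $\theta$, then for $\nu$-almost every $x$,
\begin{equation}\label{eq:leb}
|\nu'-\theta(x)\nu|(B(x,r))=o\bigl(\nu(B(x,r))\bigr)\qquad\hbox{as } r\to0.
\end{equation}

\subsection{Degeneration at generic points}

The next result is the key dynamical step. It fails for the lattices of $\K^{p,1}\subset V$, and it is here that Zariski density is used.

\begin{prop}[Complete degeneration]\label{prop:deg}
For $\nu$-almost every $x\in\La'$, the rescalings $\psi$ at $(x,r)$ satisfy $s_{q-1}(g_\psi)\to\infty$ as $r\to0$.
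\end{prop}
\begin{proof}
Let $x$ satisfy (\ref{eq:leb}) for the measures $\nu_{W'}$, where $W'$ runs through a countable dense subset of $\I'$. Denote their densities at $x$ by $\theta(W')$. Suppose that $\psi_n=(c_n\ga_n)^{-1}$ are rescalings at $(x,r_n)$ with $r_n\to0$, and that $g_n=g_{\psi_n}$ satisfies $s_{q-1}(g_n)\leq s$. We pass to subsequences freely.

Let $E_n\subset V'$ be the isotropic subspace spanned by the $q-2$ most expanded directions in a Cartan decomposition of $g_n^{-1}$. Then
\begin{equation}\label{eq:En}
J_{W'}(g_n)\geq s^{-2m}J(g_n)\qquad\hbox{for all }W'\in\I'\hbox{ containing }E_n .
\end{equation}
We use a hat to denote preimages in $y_\infty^\perp$ of subspaces of $V'$. For $\psi\in Q$, the number $J_{W'}(g_\psi)$ equals $|\psi^{-1}\om_{\hat W'}|$ up to a factor independent of $W'$.

We may assume that $c_n\to c$ and $\psi_n^{-1}\hat E_n\to U$, an isotropic subspace of dimension $q-1$. Let $M$ be large. By Corollary~\ref{cor:dist}, applied to $c^{-1}U$, there are $\eta\in\Ga$ and $u_1,u_2\supset U$ with
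$$|\eta c^{-1}\om_{u_1}|>M\,|\eta c^{-1}\om_{u_2}| .$$
Choose $W_{i,n}\supset E_n$ in $\I'$ with $\psi_n^{-1}\hat W_{i,n}\to u_i$. We may assume that $W_{i,n}\to W_i$. Choose $\tau_n\in K$ such that $\psi_n'=(\tau_n\eta\ga_n)^{-1}$ lies in $Q$. Then $\psi_n'$ is admissible, and $\psi_n^{-1}\psi_n'=c_n\eta^{-1}\tau_n^{-1}$ is bounded. Put $g_n'=g_{\psi'_n}$.

The vectors $\om_{W'}$, $W'\in\I'$, span a finite dimensional space, on which $g^{-1}$ has norm $\lesssim J(g)$. So the functions $W'\mapsto J_{W'}(g)/J(g)$ are equicontinuous. We may assume that along $(g_n)$ and $(g_n')$ they converge uniformly to functions $\phi$ and $\phi'$, both with maximum $1$. By (\ref{eq:En}) and the choice of $\eta$,
\begin{equation}\label{eq:contra}
\phi(W_2)\geq s^{-2m},\qquad\phi'(W_2)\leq s^{2m}M^{-1}\phi'(W_1)\leq s^{2m}M^{-1}.
\end{equation}

On the other hand, $\Bx(\psi_n)$ and $\Bx(\psi_n')$ lie in a ball $B(x,\lambda r_n)$ and occupy a definite fraction of its $\nu$-measure. Here $\lambda$ and the fraction depend on $\eta$ but not on $n$. By (\ref{eq:leb}), the ratio $\nu_{W'}/\nu$ of either box tends to $\theta(W')$. So (\ref{eq:vol}) gives
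$$\phi(W')\asymp\theta(W')\phi(W),\qquad\phi'(W')\asymp\theta(W')\phi'(W)$$
on a dense set of $W'$, with constants \emph{independent of $\eta$}. Since both functions have maximum $1$, it follows that $\phi\asymp\phi'$ with constants independent of $M$. For large $M$ this contradicts (\ref{eq:contra}).
\end{proof}

For $\psi\in P$ and $g=g_\psi$, put
$$\kappa(\psi)=\|g|_W\|\cdot\|g|_{W^\perp}\|,\qquad R(\psi)=J(g)/J_W(g)\geq1 .$$

\begin{lem}\label{lem:kappa}
We have $\kappa\leq R^{3/4}$ and $\kappa\leq R/s_{q-1}$.
\end{lem}
\begin{proof}
Let $t_1\geq\dots\geq t_{q-1}$ be the singular values of $g^{-1}|_W$. Then $\|g|_W\|=1/t_{q-1}$, $t_j\leq s_j$ and $\prod(s_j/t_j)=R^{1/m}$. Hence $\|g|_W\|\leq R^{1/m}/s_{q-1}$.

No exterior power of $g^{-1}$ has norm larger than $J(g)$. On $V'/W^\perp$, which is dual to $W$, the map $g^{-1}$ has singular values $1/t_j$. Since $g^{-1}$ is block triangular, we get $(t_1\cdots t_{q-2}/t_{q-1})^m\leq J(g)$, that is, $\|g|_W\|^2\leq R^{1/m}$.

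Finally, the Jacobian of $g^{-1}$ on $W^\perp$ equals $J_W(g)$, because $W^\perp/W$ is definite. So the least singular value of $g^{-1}|_{W^\perp}$ is at least $(J_W/J)^{1/m}$, that is, $\|g|_{W^\perp}\|\leq R^{1/m}$. As $m\geq2$, the claims follow.
\end{proof}

For each $r>0$, choose a maximal family of points $x_i\in\La'$ with $D(x_i,x_j)\geq r^2$ for $i\neq j$, and rescalings $\psi_i$ at $(x_i,r)$. The balls $B(x_i,r)$ cover $\La'$. By doubling, the balls $B(x_i,\lambda r)$ have bounded multiplicity for each fixed $\lambda$. Put $\kappa_r(x)=\kappa(\psi_i)$ and $R_r(x)=R(\psi_i)$, where $i$ is the first index with $x\in B(x_i,r)$. By Lemma~\ref{lem:near}, the values of $\kappa$, $R$ and $s_{q-1}$ for $\psi_i$ are comparable to those for any rescaling at $(x,r)$. From now on we identify $\La'$ with $Y$.

\begin{cor}\label{cor:L1}
As $r\to0$, we have $\kappa_r\to0$ in $L^1_{loc}(Y)$.
\end{cor}
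\begin{proof}
Choose finitely many $W_l\in\I'$ such that the $\om_{W_l}$ span the same space as all the $\om_{W'}$, and put $\nu'=\sum\nu_{W_l}$. Then $J\asymp\sum J_{W_l}$, so $R(\psi)\asymp\nu'(\Bx(\psi))/\nu(\Bx(\psi))$ by (\ref{eq:vol}). Summing over the boxes of the $\psi_i$ shows that the functions $R_r$, $r\leq 1$, are bounded in $L^1_{loc}$. By (\ref{eq:leb}), they are also bounded at almost every point as $r\to0$. The first inequality of Lemma~\ref{lem:kappa} now shows that the $\kappa_r$ are bounded in $L^{4/3}_{loc}$. The second one, together with Proposition~\ref{prop:deg}, shows that $\kappa_r\to0$ almost everywhere. Vitali's theorem applies.
\end{proof}

\subsection{Smooth approximation}

Let $F:Y\to\K^{q-1}$ be smooth. By (\ref{eq:hor}), its graph $\{f=F\}\subset\N$ is transverse to the horizontal distribution. At each point, the horizontal tangent vectors of the graph project to the graph in $V'$ of an $\R$-linear map $V'/W\to W$, the \emph{horizontal derivative} of $F$. Its class modulo $\K$-linear maps is the \emph{defect} $\Def(F)$.

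If $\psi\in P$ carries the graph of $F_1$ to the graph of $F$, then the defects differ by composition with $g|_W$ and $(g|_{V'/W})^{-1}$. The latter map is adjoint to $g|_{W^\perp}$. Hence
\begin{equation}\label{eq:def}
|\Def(F)|\circ\bar\psi\lesssim\kappa(\psi)\,|\Def(F_1)| .
\end{equation}

\begin{prop}[Approximation]\label{prop:approx}
There are smooth maps $f_r:Y\to\K^{q-1}$ such that, for every rescaling $\psi$ at $(x,r)$,
\begin{equation}\label{eq:approx}
|f_r-f|(x)\lesssim r\|g_\psi|_W\|,\qquad|\partial_bf_r|(x)\lesssim r^{-1}\|g_\psi|_W\|,\qquad|\Def(f_r)|(x)\lesssim\kappa_r(x).
\end{equation}
As $r\to0$, we have $f_r\to f$ locally uniformly and $\Def(f_r)\to0$ in $L^1_{loc}$.
\end{prop}
\begin{proof}
Fix a smooth compactly supported function $\chi\geq0$ on $Y$ which equals $1$ on $\pr(\N\cap B_0)$. Put $\chi_i=\chi\circ\bar\psi_i^{-1}$. This function equals $1$ on $B(x_i,r)$ and is supported in $B(x_i,\lambda r)$ for a uniform $\lambda$. Let $F_i$ be the map whose graph is the image under $\psi_i$ of the graph of $0$, and put
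$$f_r=\sum\chi_iF_i\Big/\sum\chi_i .$$
Since $P$ acts affinely on the fibers of $\pr$, this construction is $P$-equivariant. So $\psi^{-1}$ carries the graph of $f_r$ to the graph of the map built in the same way from the elements $\psi^{-1}\psi_i$. Near $0$ only boundedly many of these contribute, and by Lemma~\ref{lem:near} they are bounded. Hence that map has bounded value and derivative at $0$. Applying $\psi$ and using (\ref{eq:def}), we obtain (\ref{eq:approx}).

In view of Corollary~\ref{cor:L1}, it remains to show that $r\|g_\psi\|\to0$ when $r\to0$ and $x$ stays bounded. By (A2), every accumulation point of $\psi/\si_1(\psi)$ has rank one and kernel $y^\perp$, with $y$ in a member of $\mathcal F$. The kernel contains $y_\infty$, because $r\to0$. By antipodality $y=y_\infty$. So the affine maps $\psi$ subconverge to constants locally uniformly on $\A$, and their linear parts tend to $0$.
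\end{proof}

\section{Holomorphic discs in signature $(2,2)$}\label{sec:22}

In this section and the next one, $\K=\C$. We multiply the coordinates $f,w,b$ by $i$, so that
$$\<v,v\>=|z|^2+\Im(\bar a\cdot f)-\Im(\bar tw),\qquad b=w-\bar a\cdot f-i|z|^2 .$$
Then $\N\cap\A=\{b\in\R\}$ and $\D\cap\A=\{\Im b>0\}$. By (\ref{eq:hor}), the components of $\Def(F)$ are
\begin{equation}\label{eq:cdef}
\partial_{\bar a_j}F-F_j\,\partial_bF\qquad\hbox{and}\qquad\partial_{\bar z_l}F-iz_l\,\partial_bF .
\end{equation}

\begin{dfn}[Kerr function]
A function $f:\C\times\R\to\C$ is a \emph{Kerr function} if it is a locally uniform limit of smooth functions $f_j$ with $\partial_{\bar a}f_j-f_j\partial_bf_j\to0$ in $L^1_{loc}$.
\end{dfn}

By a diagonal argument, locally uniform limits of Kerr functions are Kerr functions.

No group appears in the rest of this section. We let $\La$ be \emph{any ovoid in $\C^{2,2}$ which satisfies (\ref{eq:quant}) and whose graph function is a Kerr function in every chart}.

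For $n\in\N-\La$, put $S_n=\La\cap\P(n^\perp)$. Choose orthogonal vectors $e_\pm\in n^\perp$ with $\<e_\pm,e_\pm\>=\pm1$. The isotropic planes through $n$ are spanned by $n$ and $e_-+\zeta e_+$ with $|\zeta|=1$. So $S_n$ is a circle, parametrized by
\begin{equation}\label{eq:param}
x(\zeta)=e_-+\zeta e_++\xi(\zeta),\qquad|\zeta|=1,
\end{equation}
with $\xi(\zeta)$ in the line $n$. We have $\<x(\zeta_0),x(\zeta)\>=\bar\zeta_0\zeta-1$, so $\xi$ is H\"older continuous by (\ref{eq:quant}). For $y\in\La-S_n$, the function $\ell_y(\zeta)=\<y,x(\zeta)\>$ has no zeros. In a chart with $n\subset u_\infty$, the circle $S_n$ consists of $y_\infty$ and a line $\{a=\mathrm{const}\}\subset Y$. In particular, $\La-S_n$ is connected and dense in $\La$.

\subsection{Vanishing of moments}

Let ${\mathcal A}_y$ be the algebra of functions on the unit circle generated by the quotients $\ell(x(\zeta))/\ell_y(\zeta)$, where $\ell$ runs through the linear forms on $V$.

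\begin{prop}[Moments]\label{prop:mom}
For all $n\in\N-\La$, $y\in\La-S_n$ and $h\in{\mathcal A}_y$, we have $\displaystyle\int h\,\ell_y^{-2}\,d\zeta=0$.
\end{prop}
\begin{proof}
Fix $y\in\La$ and a holomorphic polynomial $1$-form $\al$ on the affine space $\A_y=\P(V)-\P(y^\perp)$. We will define the integral $M(n)$ of $\al$ over $S_n$ for $n\in\N\cap\A_y$ and show that it vanishes.

\medskip\noindent\emph{Step 1: Definition and growth.}
In a chart with $y_\infty=y$, the lines in $\N$ through $n$ are the lines $n+\C v(n,\theta)$, $\theta\in\R/\pi\Z$, where in the coordinates $(a,f,w)$
$$v(n,\theta)=e^{i\theta}\bigl(\cos\theta,\ \sin\theta,\ \overline{a(n)}\sin\theta-\overline{f(n)}\cos\theta\bigr).$$
Each of them meets $\La$ in one point $n+\rho(n,\theta)v(n,\theta)$. The function $\rho$ is continuous and vanishes for $n\in\La$. Put
$$M(n)=\int_0^\pi\!\!\int_0^1 s\rho^2\,(d\al)_{n+s\rho v}(v,\partial_\theta v)\,ds\,d\theta .$$
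If $\rho(n,\cdot)$ is replaced by a continuous function of bounded variation, then by Stokes' theorem this expression is the integral of $\al$ over the corresponding closed curve. It also depends continuously on $\rho(n,\cdot)$ in the uniform norm. So $M(n)$ is the limit of the integrals of $\al$ over the curves obtained by smoothing $\rho(n,\cdot)$ or, equivalently, $\xi$.

The function $M$ is continuous on $\N\cap\A_y$ and vanishes on $\La-\{y\}$. For $x\in S_n$ we have $\varrho(n,y)\lesssim\dist(x,y)\lesssim\varrho(x,y)^c$. Hence $|M(n)|$ is bounded by a constant times a negative power of $\varrho(n,y)$. So for large $N$ the function
$$\Phi(n)=\<y,n\>^N\,\overline{M(n)}$$
extends continuously, by zero on $y^\perp$, to the cone of nonzero isotropic vectors.

\medskip\noindent\emph{Step 2: $\Phi$ is holomorphic on every isotropic plane $u$.}
We may assume that $y\not\subset u$, since otherwise $\Phi|_u=0$. Take a chart with $u_\infty=u$. The points of $\P(u)-\{y_\infty\}$ are $n(a)=[0:0:1:\bar a]$, and $S_{n(a)}$ is the curve
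$$b\mapsto\bigl(a,\,f(a,b),\,b+\bar af(a,b)\bigr)$$
closed up at $y_\infty$. Isolated points are removable for continuous holomorphic functions. So it suffices to show that $M(n(a))$ is holomorphic in $a$ near any $a_0$ with $n(a_0)\notin y^\perp$. We restrict $a$ to a small disc around $a_0$. Then $f(a,b)=o(|b|)$ uniformly as $b\to\pm\infty$, because the curves tend to $y_\infty$.

Let $f_j\to f$ be as in the definition of a Kerr function. Let $\chi=\chi_0(b/T)$, where $\chi_0:\R\to[0,1]$ is smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $F=\chi f_j$, and let $M_F(a)$ be the integral of $\al$ over the smooth closed curve $X(a,b)=(a,F,b+\bar aF)$. The uniform distance between the corresponding functions $\xi$ is comparable to $\sup|F-f|/(1+|b|)$. So, with the appropriate orientation, $M_F(a)\to M(n(a))$ uniformly when first $j\to\infty$ and then $T\to\infty$.

Let $H(a,f,w)$ be the coefficient of $df\wedge dw$ in $d\al$. The variation formula for integrals over closed curves gives
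$$\partial_{\bar a}M_F=\int d\al(\partial_{\bar a}X,\partial_bX)\,db=\int H(X)\,(\partial_{\bar a}F-F\partial_bF)\,db .$$
Since $\al$ is regular at $y_\infty$, we have $H=O(|w|^{-3})$ near $y_\infty$. By Cauchy's estimates, its derivatives in $f$ and $w$ are $O(|w|^{-4})$. Now
$$\partial_{\bar a}F-F\partial_bF=\chi\,(\partial_{\bar a}f_j-f_j\partial_bf_j)+(\chi-\chi^2)f_j\partial_bf_j-\chi\,(\partial_b\chi)f_j^2 .$$
The contribution of the first term tends to $0$ in $L^1(da)$ as $j\to\infty$. The other two terms are supported in $T\leq|b|\leq2T$, where $|f_j|=o(T)$ for large $j$. The third one contributes $O(1/T)$. For the second one put
$$\Psi(b,\phi)=\int_0^\phi(\chi-\chi^2)\,H(a,\chi s,b+\bar a\chi s)\,s\,ds ,$$
which is holomorphic in $\phi$. The contribution is
$$\int\partial_\phi\Psi(b,f_j)\,\partial_bf_j\,db=-\int(\partial_b\Psi)(b,f_j)\,db=O(1/T),$$
because $\partial_b\Psi=O(T^{-4}|\phi|^2)$. Hence $\partial_{\bar a}M(n(a))=0$ in the sense of distributions.

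\medskip\noindent\emph{Step 3: $\Phi=0$.}
The isotropic planes through $n$ span the complex tangent space $n^\perp$ of the cone. Each of them is locally a leaf of a smooth foliation of the cone by isotropic planes, as one sees by fixing $\theta$ in a suitable chart. So $\Phi$ is a CR function by Step 2, and a homogeneous polynomial by Lemma~\ref{lem:cr}.

Suppose that $\Phi\neq0$. Then $\La$ lies in the algebraic surface $Z=\{\Phi=0\}$, which we regard as reduced. Its singular locus has real dimension at most $2$. The same holds for the set of smooth points $x\in Z\cap\N$ with tangent plane $x^\perp$. Indeed, this set is semialgebraic, and its strata are tangent to the contact distribution of the $5$-manifold $\N$. Since $\La\cong S^3$, there is a point $x\in\La-\{y\}$ at which $Z$ is smooth and transverse to $\P(x^\perp)$.

For $n\in\N-\La$ close to $x$, the circle $S_n$ is close to $x$. So it lies in a holomorphic disc contained in $Z\cap\P(n^\perp)\cap\A_y$. Moreover, $\xi$ is a continuous solution of a nontrivial polynomial equation in $(\zeta,\xi)$, so it is piecewise algebraic and has bounded variation. By Cauchy's theorem, $M(n)=0$. Thus $\Phi$ vanishes on an open subset of a real hypersurface, a contradiction.

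\medskip\noindent\emph{Step 4: Conclusion.}
If $y\notin S_n$, then $n\in\A_y$. There are affine coordinates $X_1,X_2$ on $\P(n^\perp)\cap\A_y$ which restrict to $1/\ell_y$ and $\zeta/\ell_y$ on any curve of the form (\ref{eq:param}). On such a curve, if it is smooth, $X_1dX_2-X_2dX_1=\ell_y^{-2}d\zeta$. The function $h$ is a polynomial in $X_1,X_2$. We apply $M(n)=0$ to a polynomial form $\al$ which extends $h\cdot(X_1dX_2-X_2dX_1)$.
\end{proof}

\subsection{From moments to discs}

\begin{prop}[Discs]\label{prop:disc22}
For $n\in\N-\La$ and $y\in\La-S_n$, the winding number of $\ell_y$ is $0$ or $1$. If it is $0$, then $\xi$ extends holomorphically to the unit disc.
\end{prop}
\begin{proof}
Let $\mathcal L$ be the set of linear forms $\ell$ without zeros on $S_n$, and let ${\mathcal L}_0$ be its component containing $\<y,\cdot\>$. Since $\La-S_n$ is connected, ${\mathcal L}_0$ contains $\<y',\cdot\>$ for all $y'\in\La-S_n$. Fix $h\in{\mathcal A}_y$. The integral $\int h\,\ell_y^{-1}\ell(x(\zeta))^{-1}d\zeta$ is holomorphic in $\ell\in\mathcal L$. It vanishes near $\<y,\cdot\>$, by Proposition~\ref{prop:mom} and the geometric series. Hence
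\begin{equation}\label{eq:two}
\int\frac{h\,d\zeta}{\ell_y\,\ell_{y'}}=0\qquad\hbox{for all }h\in{\mathcal A}_y,\ y'\in\La-S_n .
\end{equation}

Fix $\zeta_0$ on the unit circle, and choose vectors $y_j\to x(\zeta_0)$ representing points of $\La-S_n$. Let $\zeta_j$ be a minimum point of $|\ell_{y_j}|$. Then $\zeta_j\to\zeta_0$, and (\ref{eq:quant}) gives
$$|\zeta-\zeta_j|\asymp\varrho(x(\zeta),x(\zeta_j))\lesssim|\ell_{y_j}(\zeta)| .$$
Apply (\ref{eq:two}) to $h-h(\zeta_j)$ and $y_j$. As $h$ is H\"older, the integrands are $O(|\zeta-\zeta_j|^{c-1})$ and hence uniformly integrable. Since $\ell_{y_j}\to\bar\zeta_0(\zeta-\zeta_0)$, we obtain in the limit
$$\int\frac{h(\zeta)-h(\zeta_0)}{\zeta-\zeta_0}\,\frac{d\zeta}{\ell_y(\zeta)}=0 .$$
Let $\Pi_+$ and $\Pi_-$ be the projections to the nonnegative and the negative Fourier modes. They preserve H\"older continuity. By the Plemelj formula, the last identity says that
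$$\Pi_\pm(h/\ell_y)=h\cdot g_\pm,\qquad\hbox{where }g_\pm=\Pi_\pm(1/\ell_y).$$
At least one of $g_+,g_-$ is nonzero.

Suppose that $g_+\neq0$. Then $h^jg_+$ extends holomorphically to the unit disc for every $j\geq0$, with sup norm at most $\|h\|_\infty^j\|g_+\|_\infty$. So the meromorphic extension $(hg_+)/g_+$ of $h$ is bounded by $\|h\|_\infty$. Thus every $h\in{\mathcal A}_y$ extends holomorphically to the disc.

Let $X_1$ be the extension of $1/\ell_y$. For $y'\in\La-S_n$, the extension of $\ell_{y'}/\ell_y$ has no zeros, because its winding number is $0$ by connectedness. Let $y'\to x(1)$. By Hurwitz's theorem, $(\zeta-1)X_1$ has no zeros in the open disc. So $\ell_y=1/X_1$ extends holomorphically without zeros, and its winding number is $0$. Moreover $x=\ell_y\cdot(x/\ell_y)$ extends holomorphically.

If $g_-\neq0$, then in the same way every $h\in{\mathcal A}_y$ extends to the exterior disc, including $\infty$. The preceding argument, with $e_+$ and $e_-$ exchanged, shows that $\ell_y/\zeta$ extends there without zeros. So the winding number of $\ell_y$ is $1$.
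\end{proof}

\section{Uniformization}\label{sec:unif}

We return to an Anosov subgroup $\Ga<U(p,q)$, $q\geq2$, whose limit set is an ovoid spanning $V$.

\subsection{Chains}

A \emph{chain} is a pair of subspaces $U\subset H\subset U^\perp$, where $U$ is isotropic of dimension $q-1$, $\P(U)\cap\La=\emptyset$, and $H/U$ has signature $(1,1)$. As before, $\La\cap\P(H)$ is a circle of the form (\ref{eq:param}), now with $\xi(\zeta)\in U$.

In a chart, the chains with $H\supset u_\infty$ are parametrized by $(a,z)\in\C^{p-1}$. They have $U=U_a$, and their circles are the lines $\{(a,z)\}\times\R\subset Y$ closed up at $y_\infty$. Since $\I$ is connected, so is the space of all chains. For each chain, $\La-\P(H)$ is connected and $\La-\P(U^\perp)$ is dense in $\La$.

\begin{prop}[Chains bound discs]\label{prop:disc}
Possibly after reversing the sign of the form if $p=q$, the map $\xi$ extends holomorphically to the unit disc for every chain. The resulting open disc $\{x(\zeta):|\zeta|<1\}\subset\D$ is disjoint from $\P(y^\perp)$ for all $y\in\La$.
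\end{prop}
\begin{proof}
Let $(U,H)$ be a chain and let $y\in\La-\P(U^\perp)$. Put $U_1=U\cap y^\perp$ and $V_1=H+y$. Then $V_1/U_1\cong\C^{2,2}$, and $\La\cap\P(V_1)$ projects to an ovoid $\La_1$ in it. This ovoid satisfies (\ref{eq:quant}), because $\La$ stays away from $\P(U_1)$.

By Witt's theorem, every chart for $\La_1$ is induced by a chart for $\La$ in which $V_1=\{a_2=\dots=a_{q-1}=0,\ z=0\}$. The graph function of $\La_1$ is then the restriction of the first component $f_1$ to this slice. By Proposition~\ref{prop:approx}, (\ref{eq:cdef}) and Fubini's theorem, $f_1$ restricts to a Kerr function of $(a_1,b)$ on almost every parallel slice. By continuity it does so on every slice.

So Proposition~\ref{prop:disc22} applies to $\La_1$ and $n=U/U_1$. The winding number of $\ell_y=\<y,x(\cdot)\>$ is $0$ or $1$, and in the first case $\ell_y$ extends holomorphically. By connectedness, the winding number is the same for all chains and all $y\in\La-\P(H)$.

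If $p>q$, the winding number is $0$. Indeed, $\La\cap\P(U^\perp)$ lifts to a set of vectors which is a graph over the sphere of isotropic vectors $e_-+v$ in $U^\perp/U$, with $v\perp e_-$. This sphere has dimension $2k+1\geq3$, and $\<y,\cdot\>$ has no zeros on the lift. If $p=q$, reversing the sign of the form exchanges the winding numbers $0$ and $1$. So we may assume that the winding number is $0$.

The points $y\in\La-\P(U^\perp)$ span $V$, so $x(\zeta)$ extends holomorphically. For $y\in\La-\P(H)$, the extension of $\ell_y$ has no zeros, by the argument principle. For $y=x(\zeta_0)$ it equals $\bar\zeta_0\zeta-1$.
\end{proof}

By the maximum principle, the closed discs depend continuously on the chain.

\subsection{The complex submanifold}

For $u\in\I$, let $\Si_u$ be the union of the open discs of the chains with $H\supset u$. In a chart with $u_\infty=u$ it is the graph
$$\Si_u=\{f=F(a,z,b),\ \Im b>0\}$$
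of a map $F$ which is continuous for $\Im b\geq0$, holomorphic in $b$, and equal to $f$ for real $b$.

\begin{prop}\label{prop:cx}
The set $\Si_u$ is a complex submanifold of dimension $p$, and $F$ is smooth for $\Im b>0$. The closure of $\Si_u$ is $\Si_u\sqcup\La$.
\end{prop}
\begin{proof}
For $r>0$, define $F_r:Y\to\C^{q-1}$ by $F_r(a,z,b)=F(a,z,b+ir^2)$. We compare $F_r$ with the approximation $f_r$. The construction of $F$ from the ovoid is $P$-equivariant, and $\psi\in P$ multiplies $\Im b$ by $r_\psi^2$. For the ovoids in the compact family $\mathcal F$, the extensions are uniformly bounded on $\{a=z=0,\ |b-i|\leq\frac12\}$. Using Cauchy's estimate and a rescaling $\psi$ at $(x,r)$, we see that $F_r$ satisfies the first two inequalities in (\ref{eq:approx}). So $\Delta=F_r-f_r$ satisfies
$$|\Delta|\cdot\bigl(|\partial_bF_r|+|\partial_bf_r|\bigr)\lesssim\|g_\psi|_W\|^2\lesssim\kappa_r .$$
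Also $\Delta\to0$ locally uniformly. With $j$ denoting components, we have
$$F_{r,j}\,\partial_bF_r-f_{r,j}\,\partial_bf_r=\Delta_j\,\partial_bF_r-(\partial_bf_{r,j})\,\Delta+\partial_b(f_{r,j}\,\Delta).$$
By Corollary~\ref{cor:L1}, this tends to $0$ in the sense of distributions. Together with Proposition~\ref{prop:approx}, it follows that the expressions (\ref{eq:cdef}) for $F_r$ tend to $0$ as distributions on $Y$.

Now pair the expressions (\ref{eq:cdef}) for $F$ with a test function of $(a,z)$. The result is a holomorphic function of $b$ on the upper half-plane whose distributional boundary value is zero. So it vanishes. Therefore, for $\Im b>0$,
\begin{equation}\label{eq:int}
\partial_{\bar a_j}F=F_j\,\partial_bF,\qquad\partial_{\bar z_l}F=iz_l\,\partial_bF,\qquad\partial_{\bar b}F=0 .
\end{equation}
By Cauchy's formula, $\partial_bF$ is locally as regular as $F$. So elliptic regularity for $\bar\partial$ shows inductively that $F$ is smooth.

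We have $db=dw-\bar a\cdot df-f\cdot d\bar a-i\bar z\cdot dz-iz\cdot d\bar z$. By (\ref{eq:int}), the terms in $d\bar a$ and $d\bar z$ cancel in the differential of $f-F(a,z,b)$ along $\Si_u$. So this differential is complex linear there, and $\Si_u$ is a complex submanifold.

Finally, consider a sequence in $\Si_u$. If its coordinates $(a,z)$ converge, then it accumulates in the closed disc of the limit chain. If $(a,z)\to\infty$, then the circles shrink to $y_\infty$ by Lemma~\ref{lem:ovoid}. The discs then shrink to $y_\infty$ as well, by the maximum principle in the affine space $\P(V)-\P(y^\perp)$ for a fixed $y\in\La'$.
\end{proof}

\begin{lem}
The submanifold $\Si=\Si_u$ does not depend on $u$. In particular, it is $\Ga$-invariant.
\end{lem}
\begin{proof}
Let $o\in\Si_u$ and $u'\in\I$. Put $H=o+u'$ and $U=u'\cap o^\perp$. No point of $\La$ is orthogonal to $o$, so $(U,H)$ is a chain. Since $H$ has codimension $p-1$, the analytic set $Z=\Si_u\cap\P(H)$ has positive dimension at each of its points. Its closure adds only points of $\La\cap\P(H)$. So $Z$ is a bounded subset of the affine space of vectors $e_-+\zeta e_++v$ with $v\in U$, and it lies over $|\zeta|<1$. The map $v-\xi(\zeta)$ is holomorphic on $Z$, continuous on $\bar Z$ and zero on $\bar Z-Z$. By the maximum principle it vanishes. Thus $o$ lies in the disc of $(U,H)$, and $o\in\Si_{u'}$.
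\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
We first show that $\Si$ is spacelike. Suppose that $T_o\Si\subset o^\perp$ contains an isotropic vector $v\neq0$. Choose an isotropic subspace $U\subset o^\perp$ of dimension $q-1$ containing $v$, and $u\in\I$ containing $U$. No point of $\La$ lies in $U$. So in a chart with $u_\infty=u$, the affine part of $\P(o+U)$ is the fiber through $o$ of the projection to $(a,z,b)$. The smooth graph $\Si_u$ has no nonzero tangent vector in this fiber, a contradiction. Hence $T_o\Si$ is definite. As $o^\perp$ has signature $(p,q-1)$ and $p>q-1$, it is positive definite.

Being a graph, $\Si$ is diffeomorphic to $\R^{2p}$. The map $o\mapsto(T_o\Si)^\perp$ is equivariant and takes values in the symmetric space of negative $q$-planes in $V$. So $\Ga$ acts properly on $\Si$. The action is cocompact because $\vcd(\Ga)=2p$.

Suppose that $\Ga$ is torsion-free. Over $\Si$ we have the orthogonal splitting
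$$V=L\oplus E\oplus N,$$
where $L$ is the tautological line bundle and $E=L\otimes T\Si$. The summands are negative, positive and negative definite, of ranks $1$, $p$ and $q-1$. The subbundles $L$ and $L\oplus E$ are holomorphic, and the derivatives of sections of $L$ lie in $L\oplus E$. So this is a polarized complex variation of Hodge structure, and it descends to $\Si/\Ga$. The curvature form of $L$, with the metric $-\<\cdot,\cdot\>$, is the K\"ahler form of the induced metric on $\Si$. By Kodaira's embedding theorem, $\Si/\Ga$ is projective.
\end{proof}

\section{Quaternionic rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:quat}]
Let $\K=\H$ and $k=p-q\geq1$. We must show that our standing assumptions, that $\La$ spans $V$ and $q\geq2$, lead to a contradiction.

Let $U$ be an isotropic subspace of dimension $q-1$ with $\P(U)\cap\La=\emptyset$. Write $U^\perp=V_1\oplus U$, where $V_1\cong\H^{k+1,1}$, and let $\mathcal C$ be the cone of nonzero isotropic vectors in $V_1$. Then $\La\cap\P(U^\perp)$ consists of the lines spanned by the vectors $v+\xi(v)$, $v\in\mathcal C$, for a continuous map $\xi:{\mathcal C}\to U$ which commutes with scalars.

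Take any chart with $U=U_0$, so that $U^\perp=\{a=0\}$. By (\ref{eq:hor}), the horizontal derivatives of a map $F$ in the $z$-directions are given by smooth vector fields in the variables $(z,b)$ which do not depend on $F$. So the $\H$-linearity of these derivatives is a \emph{linear} system of differential equations. By Proposition~\ref{prop:approx}, $f$ satisfies it in the sense of distributions. Since $f$ is continuous and the system does not involve $a$, the same holds on the slice $a=0$. As the chart varies, we obtain that the distributional derivative of $\xi$ is $\H$-linear along the distribution $v\mapsto v^\perp\cap V_1$ on $\mathcal C$.

Now regard $V_1$ as $\C^{2k+2,2}$, and write $\<\cdot,\cdot\>=h+j\beta$ with $h$ Hermitian and $\beta$ complex symplectic. The complex tangent space of $\mathcal C$ at $v$ is $\ker h(v,\cdot)$. Inside it, $v^\perp$ is the kernel of the holomorphic $1$-form $\beta(v,dv)$. The differential of this form does not vanish on $v^\perp$, because $k\geq1$. So the $(0,1)$-vector fields tangent to the distribution, together with their brackets, span all tangential $(0,1)$-directions. Hence $\xi$ is a CR map. By Lemma~\ref{lem:cr} it is complex linear. Since it commutes with $j$, it is $\H$-linear.

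Given distinct $x,y\in\La$, choose $u\in\I$ containing $y$ and put $U=u\cap x^\perp$. Then $\P(U)\cap\La=\emptyset$ and $x,y\subset U^\perp$. By the linearity of $\xi$, the set $\La$ contains all isotropic lines in $x+y$. So $\La$ is invariant under $\exp(\mathfrak t_y)$ for every $y\in\La$. By Lemma~\ref{lem:zar} it is invariant under $Sp(p,q)$, and $\La=\N$. But $\N$ is not antipodal for $q\geq2$.
\end{proof}

\section{Closed anti-de Sitter manifolds}

Let $V=\C^{2,2}$. The group $SU(2,2)$ preserves a real form $\R^{4,2}$ of $\bigwedge^2V$, and this identifies $PU(2,2)$ with $SO_o(4,2)/\{\pm1\}$. We take $\AdS^5$ to be the space of negative lines in $\R^{4,2}$. The symmetric space $X$ of this group is both the space of negative planes $\lambda\subset V$ and the space of negative planes $\Pi\subset\R^{4,2}$. The circles $\P(\Pi)$ are the timelike geodesics of $\AdS^5$, and each of them generates $\pi_1(\AdS^5)\cong\Z$.

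Let $S$ be a compact complex surface, and let $\varphi:\tilde S\to\D$ be an equivariant spacelike holomorphic immersion. As above, it defines a variation of Hodge structure $V=L\oplus E\oplus N$ on $\tilde S$. Its Higgs field has two components. The first is the isometry $T\tilde S\cong\Hom(L,E)$. The second is the second fundamental form $\II$, a holomorphic symmetric form on $T\tilde S$ with values in $\Hom(L,N)$. The function $|\det\II|$ descends to $S$.

\begin{lem}[Schwarz lemma]\label{lem:schwarz}
Either $|\det\II|<1$ everywhere, or $\tilde S$ is the bidisc.
\end{lem}
\begin{proof}
By Griffiths' curvature formula \cite{Gr}, the curvatures of $L$ and $N$ in a direction $v$ are $\Theta_L=|v|^2$ and $\Theta_N=-|\II(v,\cdot)|^2$. The curvature of $\det E$ is $-\Theta_L-\Theta_N$. So the canonical bundle $K_{\tilde S}=L^2\otimes\det E^{-1}$ has curvature $3\Theta_L+\Theta_N$. Thus $\det\II$ is a holomorphic section of the line bundle $(K_{\tilde S}\otimes L^{-1}\otimes N)^2$, whose curvature is $4(\Theta_L+\Theta_N)$. Where $\det\II\neq0$, the function $h=\log|\det\II|^2$ therefore satisfies
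$$\operatorname{tr}\partial\bar\partial h=4\bigl(|\II|^2-2\bigr)\geq8\bigl(|\det\II|-1\bigr)\geq4h .$$
Since $S$ is compact, $h\leq0$. By the strong maximum principle, either $|\det\II|<1$ everywhere or $h\equiv0$.

In the second case, both singular values of $\II$ equal $1$. Then $\II$ is a holomorphic isometry $T\tilde S\to T^*\tilde S\otimes\Hom(L,N)$ and hence parallel. Its two null directions are orthogonal parallel line fields. By de Rham's theorem, $\tilde S$ is a product of two complete simply connected curves. These have constant negative curvature by the Gauss equation, because $\II$ vanishes on each of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ads}]
(i) The negative planes $\lambda=L\oplus N$ define an equivariant map $\tilde S\to X$. Let $\tilde M\to\tilde S$ be the pullback of the bundle of circles $\P(\Pi)$. Let $\delta:\tilde M\to\AdS^5$ be the tautological map, and put $M(S,\varphi)=\tilde M/\pi_1(S)$.

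The map $\delta$ is a local diffeomorphism provided that every nonzero $v\in T\tilde S$ is sent to an injective element of $TX=\Hom(\Pi,\Pi^\perp)$. An element of $TX=\Hom(\lambda,\lambda^\perp)$ with singular values $t_1\geq t_2$ acts on $V$ with eigenvalues $\pm t_1,\pm t_2$. It acts on $\bigwedge^2V$ with eigenvalues $\pm t_1\pm t_2,0,0$. So it is injective on $\Pi$ if and only if $t_1\neq t_2$.

The image of $v$ sends unit vectors of $L$ and $N$, up to phases, to $v$ and to the vector dual to $\II(v,\cdot)$. Let $|v|=1$. Then $t_1=t_2$ means that $\II(v,v)=0$ and $|\II(v,\cdot)|=1$. This implies $|\det\II|=1$, which Lemma~\ref{lem:schwarz} excludes. So $\delta$ is the developing map of an anti-de Sitter structure on $M(S,\varphi)$, and the fibers are timelike geodesics.

Closed Lorentz manifolds of constant curvature are geodesically complete \cite{Kl}, so $\delta$ is a covering map. It is surjective on fundamental groups, because it maps the fibers bijectively onto timelike geodesics. Hence $\delta$ is a diffeomorphism.

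(ii) By completeness and the finiteness of levels theorem \cite{KR,Z}, a closed anti-de Sitter $5$-manifold has a finite cover which finitely covers a compact quotient of $\AdS^5$ by a discrete group acting properly. After passing to a further finite cover, we may assume that this group is a torsion-free subgroup $\Ga<SU(2,2)$.

By \cite{KT}, a discrete subgroup of $SO_o(4,2)$ which acts properly and cocompactly on $SO_o(4,2)/SO_o(4,1)$ is Anosov with respect to the isotropic planes of $\R^{4,2}$ and has virtual cohomological dimension $4$. These planes correspond to the isotropic lines of $\C^{2,2}$. So Theorem~\ref{thm:unif} applies, and it provides a smooth projective surface $S=\Si/\Ga$ with the inclusion $\varphi:\Si\to\D$. Since $\Ga$ is word hyperbolic, $\Si$ is not the bidisc. By the proof of (i), $\delta$ induces an isometry $M(S,\varphi)\to\AdS^5/\Ga$.
\end{proof}

\end{document}
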